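# Computing the gaps of thresholds in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that computes the exact gap numbers of log canonical thresholds in every dimension, for any effectively given closed DCC sets of rational coefficients. More precisely, it decides whether an interval with rational endpoints contains a threshold. For coefficient sets closed under adjunction, we also compute the gap numbers of anticanonical and $\mathbb R$-complementary thresholds and bound the extremal pairs. The same method computes the minimal volume of $n$-folds of general type.

## 1. Introduction

### 1.1. Background

For $\Gamma\subseteq[0,1]$ and $J\subseteq\mathbb R_{>0}$, let $\mathrm{LCT}_n(\Gamma,J)$ be the set of thresholds $\mathrm{lct}(X,B;M)$ with $\dim X=n$, $B\in\Gamma$ and $M\in J$. Let $\mathbb R\text{-}\mathrm{CT}_n(\Gamma,J)$ be the corresponding set of $\mathbb R$-complementary thresholds on Fano type contractions.

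**Theorem 1.1** ([HMX14, Theorem 1.1], [Sho20, Theorem 21]). *When $\Gamma$ and $J$ are DCC sets, both of these sets satisfy the ACC.*

Thus there is a largest threshold below any $s>0$. We call it the *gap number below $s$*. The proofs of Theorem 1.1 argue by contradiction with infinite sequences and do not produce this number.

Explicit results have come from the theory of surfaces. They include Kollár's value $41/42$ for threefold log canonical thresholds [Kol94], the estimates of Alexeev and Mori [AM04], and the value $12/13$ of Liu and Shokurov for $\mathbb R$-complementary thresholds on surfaces without boundary [LS23]. He and Shokurov recently proposed an algorithm for surfaces with rational hyperstandard coefficients. They applied it to a set $\Gamma(\mathcal N_1)$ from the theory of complements.

**Theorem 1.2** ([HS26]). *In dimension two, for $\Gamma=\Gamma(\mathcal N_1)$ and $J=\mathbb N=\{1,2,\dots\}$, the gap number below $1$ is $1-\frac1{252}$ for log canonical thresholds and $1-\frac1{127260}$ for $\mathbb R$-complementary thresholds.*

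To our knowledge, no such procedure was available in arbitrary dimension. One can enumerate thresholds, and the problem is to know when to stop. A lower bound for the width of the gap does not suffice, because thresholds accumulate from above and the underlying pairs are unbounded.

### 1.2. Main results

A set $S\subseteq\mathbb Q$ is *computable* if it comes with a program deciding whether a given bounded interval with rational endpoints meets $S$. Single points count as intervals. We call $S$ *admissible* if it is computable, closed in $\mathbb R$, and satisfies the DCC. Rational hyperstandard sets and $\mathbb N$ are admissible. An admissible set may have infinitely many accumulation points.

We always assume $\{0,1\}\subseteq\Gamma\subseteq[0,1]$ and $\emptyset\ne J\subseteq\mathbb Q_{>0}$. Let $J_+$ be the set of finite sums of elements of $J$, including $0$. Let $\Gamma_+$ be the set of sums of elements of $\Gamma$ that are at most $1$, and put
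$$\widetilde\Gamma=\Big\{\frac{m-1+f}{m}\ \Big|\ m\in\mathbb N,\ f\in\Gamma_+\Big\}.$$

We begin with local thresholds.

**Theorem 1.3.** *There is an algorithm which, given $n$, admissible sets $\Gamma$ and $J$, and an interval with rational endpoints, decides whether the interval meets $\mathrm{LCT}_n(\Gamma,J)$.*

**Corollary 1.4.** *The gap number of $\mathrm{LCT}_n(\Gamma,J)$ below any rational $s>0$ can be computed exactly.*

For global thresholds we assume $\Gamma=\widetilde\Gamma$. This holds for the standard set and for all the sets $\Gamma(\mathcal N)$ of [HS26].

**Theorem 1.5.** *Let $\Gamma=\widetilde\Gamma$ be admissible and let $s\in(0,1]$ be rational. Consider klt pairs $(X,B+tF)$ of dimension $n$ with $K_X+B+tF\equiv0$. Here $X$ is projective and $\mathbb Q$-factorial with $\rho(X)=1$, $B\in\Gamma$, and $F\neq0$ is an effective Weil divisor. One can compute the largest $t<s$ that occurs. One can also compute $d$ such that every pair attaining it has a projective embedding in which $X$ and $\mathrm{Supp}(B+F)$ have degree at most $d$.*

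**Theorem 1.6.** *If $\Gamma=\widetilde\Gamma$ is admissible, then $\mathbb R\text{-}\mathrm{CT}_n(\Gamma,\mathbb N)$ is computable, uniformly in $n$ and $\Gamma$. Its gap numbers are those of Theorem 1.5.*

The proof also gives the following.

**Theorem 1.7.** *One can compute the minimal canonical volume of smooth projective $n$-folds of general type. If $\Gamma$ is admissible and has $1$ as its unique accumulation point, one can compute the minimal volume of projective lc pairs of general type of dimension $n$ with coefficients in $\Gamma$.*

The algorithm rests on a dichotomy. Next to a threshold of lower dimension, we construct new thresholds by a cone construction. Away from such thresholds, the relevant Fano varieties lie in a computable bounded family. The question then becomes an arithmetic one, which we decide in Section 3.

The induction follows the outline of [HMX14]. We replace its use of the DCC for volumes by an effective bound on Cartier indices. That bound combines Birkar's estimate on bounded models [Bir19, Proposition 4.2] with local volumes [BJ20, XZ21]. A similar passage from thresholds to local volumes to indices appears in [HQZ25].

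The algorithm is far too slow for practical use, and it gives no closed formula. In particular, we do not prove Kollár's conjectured value of the gap. We only reduce it to a finite computation in each dimension (Example 5.1).

## 2. Preliminaries

**Convention 2.1.** The ground field is $\mathbb C$, and divisors have rational coefficients. "One can compute" refers to a single algorithm whose input is the stated data. A *0-pair* is a projective lc pair $(X,\Phi)$ with $K_X+\Phi\equiv0$. Log discrepancies are written $a(E;X,\Phi)$, and the condition "$\epsilon$-lc" includes divisors on $X$. The map given by $|\lfloor D\rfloor|$ is $\phi_D$. We use the minimal model program and the extraction of divisors from [BCHM10], as well as dlt modifications.

### 2.1. Thresholds and adjunction

For an lc pair $(X,B)$ and a nonzero effective $\mathbb Q$-Cartier divisor $M$, the number $\mathrm{lct}(X,B;M)$ is the largest $t$ with $(X,B+tM)$ lc. An $\mathbb R$-complement of $(X/Z,B)$ is a real boundary $B^+\ge B$ with $(X,B^+)$ lc and $K_X+B^+\sim_{\mathbb R,Z}0$. If one exists, $\mathbb R\text{-}\mathrm{ct}(X/Z,B;F)$ is the supremum of those $t$ for which $B+tF$ has one.

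**Lemma 2.2** ([Sho20, Lemma 14]). *Every $t\in\mathbb R\text{-}\mathrm{CT}_n(\Gamma,\mathbb N)$ has one of the following properties.*

1. *It lies in $\mathrm{LCT}_k(\Gamma,\mathbb N)$ for some $k\le n$.*
2. *There is a 0-pair $(X,B+tF)$ of dimension at most $n$, with $X$ $\mathbb Q$-factorial, $\rho(X)=1$, $B\in\Gamma$ and $0\ne F\in\mathbb N$.*

We recall adjunction; see [MP04, §4] and [HMX14, §4]. If $(X,S+\sum b_iD_i)$ is lc and $b_i\in\Gamma$, the different on the normalization of $S$ has coefficients in $\widetilde\Gamma$. If the pair is $\mathbb Q$-factorial and dlt, then for each prime divisor $P\subset S$ there are integers $m\ge1$ and $r_i\ge0$ with
$$\mathrm{mult}_P(D_i|_S)=\frac{r_i}m,\qquad \mathrm{mult}_P\,\mathrm{Diff}_S\Big(\sum b_iD_i\Big)=\frac{m-1+\sum r_ib_i}{m}.\tag{1}$$

### 2.2. Linear systems and local volumes

The next statement is the proof of [HMX14, Lemma 7.1] with its constants recorded.

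**Proposition 2.3.** *Let $(X,\Delta)$ be a projective klt pair of dimension $n$, with $\Delta\in\Gamma$ and $L=K_X+\Delta$ ample. Let $r\in\mathbb N$ be such that $\phi_{r(K_U+\Psi)}$ is birational for every projective lc pair $(U,\Psi)$ of general type, of dimension less than $n$, with coefficients in*
$$\{1-t\mid t\in\mathrm{LCT}_{n-1}(\widetilde\Gamma,\mathbb N)\}\cup\{1\}.$$
*If $k\in\mathbb N$, $\mathrm{vol}(kL)>(2n)^n$, and $m$ is a positive multiple of $(4n^2r+1)k$, then $\phi_{K_X+\lceil mL\rceil}$ is birational.*

*Proof.* Take two general points $x,y$. After possibly exchanging them, the volume condition and tie breaking give $0\le\Delta'\sim_{\mathbb Q}(1-\delta)kL$, with $\delta>0$, with the following properties. The pair $(X,\Delta+\Delta')$ is not klt at $y$. It is lc at $x$, with a unique lc place whose centre $V$ contains $x$. These centres move in covering families.

By [HMX14, Theorem 4.2], the normalization $V^\nu$ carries a boundary $\Theta$ with coefficients in the displayed set such that $(K_X+\Delta+\Delta')|_{V^\nu}-(K_{V^\nu}+\Theta)$ is pseudo-effective. Moreover, $K_U+\Psi\ge L|_U$ on a log resolution $U$, where $\Psi$ is the strict transform of $\Theta$ plus the exceptional divisor.

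Hence $D=\lfloor r(K_{V^\nu}+\Theta)\rfloor$ defines a birational map, and $\gamma kL|_{V^\nu}-D$ is pseudo-effective for $\gamma=2r$. Under these conditions, [HMX14, Theorem 3.5.4] says that $(2(\dim V)^2\gamma+1)kL$ is potentially birational. So is $mL$, and [HMX13, Lemma 2.3.4] gives the conclusion. ∎

**Proposition 2.4.** *Let $X$ be a normal projective variety of dimension $n$.*

1. ([HMX13, Lemma 3.2]) *Let $H$ be a free Cartier divisor with $\phi_H$ birational, let $D$ be reduced, and put $H_1=(4n+2)H$. Then $D\cdot H_1^{n-1}\le2^n\mathrm{vol}(K_X+D+H_1)$.*
2. ([Kol93, Theorem 1.1 and Lemma 1.2]) *There is an explicit integer $e(n)$ with the following property. If $(X,\Phi)$ is klt, $L$ is ample and Cartier, and $L-(K_X+\Phi)$ is ample, then $e(n)L$ is very ample.*
3. ([XZ21, Corollary 1.4]) *If $(X,\Phi)$ is klt, the Cartier index at a closed point $x$ of any $\mathbb Q$-Cartier Weil divisor is at most $n^n/\widehat{\mathrm{vol}}(x,X,\Phi)$.*

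Here $\widehat{\mathrm{vol}}(x,X,\Phi)$ is the infimum of $a(v;X,\Phi)^n\mathrm{vol}(v)$ over the real valuations $v$ centred at $x$ of finite log discrepancy.

### 2.3. Cones

Let $X$ be a $\mathbb Q$-factorial klt Fano variety with $\rho(X)=1$. Let $L=\sum_{i\in I}D_i/l_i\neq0$, with distinct prime divisors $D_i$ and $l_i\in\mathbb N$. For any other prime divisor $D_i$ put $l_i=1$. Define
$$R=\bigoplus_{j\ge0}H^0(X,\lfloor jL\rfloor),\qquad C=\mathrm{Spec}\,R,\qquad P=\mathrm{Proj}\,R[z],\quad\deg z=1.$$
Let $C_i$ be the cone over $D_i$. Let $X_\infty\cong X$ be the divisor at infinity, and let $X_0\cong X$ be the exceptional divisor of the weighted blow-up of the vertex. We use the following standard facts (cf. [Kol04]).

- The variety $P$ is $\mathbb Q$-factorial and $\rho(P)=1$.
- The different of $\sum b_iC_i$, on $X_\infty$ as well as on $X_0$, is $\Theta=\sum\frac{l_i-1+b_i}{l_i}D_i$.
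- If $K_X+\Theta\equiv-uL$, then $a(X_0;C,\sum b_iC_i)=u$. If $(X,\Theta)$ is klt and $u>0$, then $(C,\sum b_iC_i)$ is klt.
- The element $1\in R_1$ is a function $\varphi$ on $C$ with divisor $\sum_{i\in I}C_i$.

### 2.4. Bounded families

Let $\mathfrak B(n,d)$ be the set of pairs $(Z,G)$, where $Z\subseteq\mathbb P^d$ is an integral variety of dimension $n$ and degree at most $d$, and $G\not\supseteq Z$ is a hypersurface of degree at most $d$.

A *marked resolution* of $(Z,G)$ consists of a projective resolution $\pi\colon W\to Z$, a very ample divisor $H'$ on $W$, and a simple normal crossing divisor $\Sigma_W$ containing $\pi^{-1}(G)$ and all exceptional divisors. Put $H=\pi^*\mathcal O(1)$. The *numerical type* of the marked resolution is the table of all intersection numbers of $K_W$, $H$, $H'$ and the components of $\Sigma_W$.

**Lemma 2.5.** *Given $n$ and $d$, one can compute a finite list of numerical types, each of which occurs, such that every member of $\mathfrak B(n,d)$ has a marked resolution with type in the list.*

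*Proof.* Each $Z$ is cut out set-theoretically by $d+1$ forms of degree $d$. So the pairs occur as reduced fibres of an explicit family of finite type over $\mathbb Q$.

Let $T$ be an irreducible subvariety of its base, defined over $\overline{\mathbb Q}$. Over a finite extension of $\overline{\mathbb Q}(T)$, decompose the generic fibre into geometrically integral components. If it belongs to $\mathfrak B(n,d)$, compute a marked resolution [BM97], enlarging the field so that the components of $\Sigma_W$ are geometrically integral.

By elimination theory, compute a finite cover of a dense open subset of $T$ over which these data spread out and retain their properties on every fibre. The numerical type is constant there. Record it and repeat with the components of the complement in $T$. The dimension drops at each repetition. ∎

## 3. Gap numbers for coefficient sets

Order $\mathbb R^k$ coordinatewise. A subset $Q$ is *order-convex* if $x\le y\le z$ and $x,z\in Q$ imply $y\in Q$.

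**Lemma 3.1.** *Let $S_1,\dots,S_k$ be bounded admissible sets. Let $Q\subseteq\mathbb R^k$ be an order-convex semialgebraic set defined over $\mathbb Q$. Then one can decide whether $Q$ meets $\prod S_i$.*

*Proof.* Cut the real line at the multiples of $1/l!$. Let $S_i^{(l)}$ be the union of the cut points in $S_i$ and the closures of the open pieces that meet $S_i$. This is a computable finite union of closed intervals containing $S_i$.

We claim that if $Q$ meets $\prod S_i^{(l)}$ for every $l$, then it meets $\prod S_i$. Choose $x^{(l)}\in Q\cap\prod S_i^{(l)}$ and pass to a subsequence converging to some $x$. Since $S_i$ is closed, $x_i\in S_i$. In particular, $x_i$ is rational, so it is a cut point for large $l$.

By the DCC, $S_i$ misses an interval $(x_i,x_i+\epsilon)$. Hence $x_i^{(l)}\le x_i$ for large $l$. If $x_i$ is isolated in $S_i$, the same argument gives $x_i^{(l)}=x_i$.

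After passing to a further subsequence, each coordinate is either constant or strictly increasing to an accumulation point of $S_i$. Fix an index $l_0$. In the first case put $y_i=x_i$. In the second choose $y_i\in S_i\cap(x_i^{(l_0)},x_i)$. Then $x^{(l_0)}\le y\le x^{(l)}$ for large $l$, so $y\in Q$. This proves the claim.

Now run two searches in parallel. One looks for a rational point of $Q\cap\prod S_i$. The other uses Tarski's algorithm to look for $l$ with $Q\cap\prod S_i^{(l)}=\emptyset$. Exactly one succeeds. ∎

Following [HS26], let $\alpha_u(\Gamma)$ be the least sum of elements of $\Gamma$ that exceeds $u$.

**Corollary 3.2.** *Let $\Gamma$ and $J$ be admissible. Then so are $\Gamma_+$, $J_+$, $\widetilde\Gamma$ and*
$$\Gamma^\flat=\Gamma\cup\{(1-1/l)\gamma\mid l\in\mathbb N,\ \gamma\in\Gamma\}.$$
*One can compute $\alpha_u(\Gamma)$ for every rational $u\ge0$.*

*Proof.* Consider a rational function over $\mathbb Q$ that is continuous and nondecreasing on a box containing $\prod S_i$. The image of $\prod S_i$ is closed and satisfies the DCC. Preimages of intervals are order-convex, so the image is admissible by Lemma 3.1.

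The least element above $u$ of an admissible set, when it exists, is found by searching for an element $w>u$ such that $(u,w)$ misses the set. This gives $\alpha_0(\Gamma)$ and $\min J$, and thus bounds the number of nonzero summands in any bounded sum.

Now apply the first paragraph to sums, to $1-(1-x)(1-f)$, and to $x\gamma$, with $x$ in the standard set $\{1-1/l\mid l\in\mathbb N\}\cup\{1\}$. ∎

## 4. Gap numbers for thresholds

### 4.1. Reduction to Picard number one

We consider a boundary $\Phi$ together with an effective divisor $M$, the direction in which $\Phi$ is to be increased. For $\mathcal S\subseteq[0,1]\times\mathbb R_{\ge0}$, we write $(\Phi,M)\in\mathcal S$ if $(\mathrm{mult}_D\Phi,\mathrm{mult}_DM)\in\mathcal S$ for every prime divisor $D$.

**Definition 4.1.** The set $\mathcal S$ is *stable* if it contains $(0,0)$ and $(1,0)$ and satisfies the following conditions.

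(a) If $(\varphi_i,\mu_i)\in\mathcal S$, with repetitions allowed, and $\sum\varphi_i\le1$, then $\big(\frac{m-1+\sum\varphi_i}m,\frac{\sum\mu_i}m\big)\in\mathcal S$ for all $m\in\mathbb N$.

(b) If $(\varphi,\mu)\in\mathcal S$ and $\varphi\in\{0,1\}$, then $\mu=0$.

A *Fano triple* $(X,\Phi,M)$ is a $\mathbb Q$-factorial klt 0-pair with $\rho(X)=1$, together with an effective divisor $M\ne0$ supported on $\mathrm{Supp}\,\Phi$.

The next lemma is a form of the reductions in [HMX14, §§5, 11].

**Lemma 4.2.** *Let $\mathcal S$ be stable. Let $(X,\Phi)$ be an lc pair of dimension $n$, with $(\Phi,M)\in\mathcal S$ and $M\neq0$.*

1. *If $(X,\Phi)$ is a klt 0-pair, there is a Fano triple of dimension at most $n$ whose pairs of coefficients are among those of $(\Phi,M)$.*
2. *If $(X,\Phi)$ is a non-klt 0-pair, there is a Fano triple of dimension less than $n$ with coefficients in $\mathcal S$.*
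3. *The conclusion of (2) also holds if $M$ is $\mathbb Q$-Cartier and $(X,\Phi+\epsilon M)$ is not lc for any $\epsilon>0$.*

*Proof.* We prove (1) and (2) by induction on $n$. Pass to a $\mathbb Q$-factorial dlt modification, which is small in case (1), and take the strict transform of $M$. For small $\epsilon>0$, run a $(K_X+\Phi-\epsilon M)$-MMP. It is crepant for $(X,\Phi)$, and $M$ is positive on each of its extremal rays. It ends with a Mori fibre space $X'\to Z$ on which $M$ is relatively ample.

If a component $S$ of $\lfloor\Phi\rfloor$ is contracted, then $M|_S\ne0$ just before the contraction. We apply (1) of §2.1 and induction to $S$. If $\dim Z>0$, we apply induction to a general fibre.

Otherwise $\rho(X')=1$ and all components of $\lfloor\Phi\rfloor$ survive. This proves assertion (1). In case (2), choose a component $S$ of $\lfloor\Phi\rfloor$. If $n\ge2$, restrict to $S$. If $n=1$, then $\deg(\Phi-S)=1$, so $(1,\deg M)\in\mathcal S$ by (a). This contradicts (b).

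For (3), let $\pi\colon Y\to X$ be a $\mathbb Q$-factorial dlt modification. Write $\pi^*M=M_Y+E$, with $E\geq 0$ exceptional. By (b), $(Y,\Phi_Y+\epsilon M_Y)$ is dlt for small $\epsilon$, so $E\ne0$.

By the negativity lemma [BCHM10, Lemma 3.6.2], some component $S$ of $E$ is covered by contracted curves on which $E$ is negative. On these curves $M_Y$ is positive. Adjunction to a general fibre of the Stein factorization of $S\to X$ gives a 0-pair of smaller dimension on which $M_Y$ is nonzero. Apply (1) or (2). ∎

**Construction 4.3.** A *coefficient function* is a function
$$c(s)=\frac{m-1+f+sg}{m},\qquad m\in\mathbb N,\ f\in\Gamma_+,\ g\in J_+.$$
For rational $t>0$, let $\mathcal S_t$ be the set of pairs $(c(t),g/m)$ with $c(t)\le1$. If $(\Phi,M)\in\mathcal S_t$, we put $\Delta_s=\Phi+(s-t)M$. The coefficients of $\Delta_s$ are coefficient functions.

The set $\mathcal S_t$ satisfies (a). Indeed, suppose $\sum c_i(t)\le1$. If two summands have $m_i\ge2$, both are the constant $1/2$ and all others vanish. Otherwise the sum is a coefficient function, and so is $(m-1+\sum c_i)/m$. The same computation shows that $\Gamma\mapsto\widetilde\Gamma$ is idempotent.

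Condition (b) fails exactly when $t$ lies in
$$T_0=\{(1-f)/g\mid f\in\Gamma_+,\ f<1,\ g\in J_+,\ g>0\}.$$
Let $T_n=T_n(\Gamma,J)$ consist of $T_0$ and all $t$ for which there is a Fano triple of dimension at most $n$ with coefficients in $\mathcal S_t$. Then:

(∗) *If $(\Phi,M)\in\mathcal S_t$ satisfies the hypothesis of Lemma 4.2(2) or (3) in dimension at most $n$, then $t\in T_{n-1}$.*

**Proposition 4.4** (cf. [HMX14, Proposition 11.5]). *We have $\mathrm{LCT}_{n+1}(\Gamma,J)\subseteq T_n\cup\{0\}$, with equality for $n\ge1$.*

*Proof.* The inclusion follows from (∗), and $0$ is a threshold since $1\in\Gamma$. If $f+tg=1$, then $t$ is realized by distinct lines through the origin of $\mathbb A^2$. Take one line with coefficient $1$ and one for each summand of $f$ and of $g$.

Now take a Fano triple with $\Delta_s=\sum\frac{m_i-1+f_i+sg_i}{m_i}D_i$, and form the cone $C$ for $L=\sum D_i/m_i$. For each summand of $f_i$ or $g_i$, choose a divisor obtained from $C_i$ by adding general terms of high degree to its equation. By Bertini's theorem these divisors are reduced and have no common components. They define $B\in\Gamma$ and $M\in J$ on $C$.

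The different of $B+tM$ on $X_0$ is $\Delta_t$, and $a(X_0;C,B+tM)=0$. By inversion of adjunction, $\mathrm{lct}(C,B;M)=t$ near the vertex. Products with affine spaces raise the dimension. ∎

We prove the following three statements together.

**Theorem 4.5.** *Let $n\ge0$, and let $\Gamma$ and $J$ be admissible.*

- $(\mathrm G_n)$ *One can compute $\beta\in(0,1)\cap\mathbb Q$ with the following property. If $(X,\Phi)$ is a 0-pair of dimension at most $n$, and $\beta\Delta\le\Phi\le\Delta$ for some $\Delta\in\Gamma$, then $\Phi=\Delta$.*
- $(\mathrm B_n)$ *One can compute $r\in\mathbb N$ such that $\phi_{r(K_X+\Delta)}$ is birational for every projective lc pair of general type of dimension at most $n$ with $\Delta\in\Gamma$.*
- $(\mathrm T_n)$ *The set $T_n$ is computable, closed in $(0,\infty)$, and satisfies the ACC.*

For $n=0$, the first two statements are empty. The third follows from the proof of Corollary 3.2, applied to $-(1-f)/g$. Here $g$ is bounded when the threshold is bounded away from $0$, and $T_0$ accumulates at $0$.

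From now on, fix $n\ge1$ and assume the theorem for $n-1$ and all admissible sets. Then $\{1-t\mid t\in T_{n-1}(\widetilde\Gamma,\mathbb N)\}\cup\{1\}$ is admissible. By Proposition 4.4 and $(\mathrm B_{n-1})$, **the integer $r$ in Proposition 2.3 can be computed for every admissible $\Gamma$.**

### 4.2. Cartier indices

**Lemma 4.6.** *Given $n$ and rational $\epsilon\in(0,1]$ and $V>0$, one can compute $N\in\mathbb N$ with the following property. Let $(X,\Phi)$ be a projective $\epsilon$-lc pair of dimension $n$ with $K_X+\Phi$ nef, and put $\Sigma=\mathrm{Supp}\,\Phi$. Suppose that $A$ is an ample divisor such that*

- *$\phi_A$ is birational and $A^n\le V$;*
- *$A-(K_X+\Sigma)$ is $\mathbb Q$-linearly equivalent to an effective divisor.*

*Then $ND$ is Cartier for every $\mathbb Q$-Cartier Weil divisor $D$ on $X$.*

*Proof.* **Step 1: a bounded model.** Let $Z$ be the image of $\phi_A$. Let $q\colon U\to X$ be a log resolution on which $\phi_A$ is a morphism, and let $H$ be the pullback of a hyperplane. Then $q^*A-H$ is pseudo-effective, so $\deg Z\le V$.

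Let $D_U$ be the strict transform of $\Sigma$ plus the reduced $q$-exceptional divisor. Pushing forward to $X$ gives
$$\mathrm{vol}(K_U+D_U+(4n+2)H)\le(4n+3)^nV.$$
By Proposition 2.4(1), the divisorial part of the image of $D_U$ in $Z$ has computably bounded degree. It therefore lies in a hypersurface $G$ with $(Z,G)\in\mathfrak B(n,d)$, for a computable $d$.

Take a marked resolution $(W,\Sigma_W,H')$ from Lemma 2.5. By Siu's inequality, $cH-H'$ is big once $cH^n>nH^{n-1}\cdot H'$. So we can compute one integer $c$ that works for the whole list.

Replace $U$ by a higher model with a morphism $p\colon U\to W$, and write $K_W+\Phi_W=p_*q^*(K_X+\Phi)$. A prime divisor on $W$ outside $\Sigma_W$ is a divisor on $X$ outside $\Sigma$. Hence $\Phi_W\le(1-\epsilon)\Sigma_W$.

**Step 2: thresholds.** Let $0\le D\sim_{\mathbb Q}A$, and put $D_W=p_*q^*D$. The divisors $q^*A$ and $p^*H'$ are nef, and $cq^*A-p^*H'$ is pseudo-effective. Thus
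$$\mathrm{mult}_wD_W\le D_W\cdot H'^{\,n-1}\le c^{n-1}V\qquad(w\in W).$$
Put $\kappa=\epsilon/(c^{n-1}V+1)$. The divisor $(\kappa/\epsilon)D_W$ has multiplicities less than $1$, so it defines a klt pair. By convexity, $(W,(1-\epsilon)\Sigma_W+\kappa D_W)$ is klt.

Since $K_X+\Phi+\kappa D$ is nef, the negativity lemma gives
$$q^*(K_X+\Phi+\kappa D)\le p^*(K_W+\Phi_W+\kappa D_W).$$
Therefore $(X,\Phi+\kappa D)$ is klt.

**Step 3: local volumes.** Let $v$ be a valuation centred at a closed point $x$. If $\tau^n\mathrm{vol}(v)<A^n$, counting sections gives $0\le D\sim_{\mathbb Q}A$ with $v(D)\ge\tau$. By Step 2, $a(v;X,\Phi)\ge\kappa\tau$. It follows that
$$\widehat{\mathrm{vol}}(x,X,\Phi)\ge\kappa^nA^n\ge\kappa^n.$$
By Proposition 2.4(3), we may take $N=\lceil(n/\kappa)^n\rceil!$. ∎

### 4.3. Effective boundedness

**Set-up 4.7.** Let $\Gamma=\widetilde\Gamma$ be admissible. If $1/\alpha_1(\Gamma)<\beta<1$, the set
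$$\mathcal S^\beta=\{(\varphi,\delta-\varphi)\mid\delta\in\Gamma,\ \beta\delta\le\varphi\le\delta\}$$
is stable. Indeed, $\sum\varphi_i\le1$ implies $\sum\delta_i<\alpha_1(\Gamma)$, and hence $\sum\delta_i\le1$.

Compute $\beta_0>1/\alpha_1(\Gamma)$ satisfying $(\mathrm G_{n-1})$, and put $\eta_0=(1-\beta_0)/2$. Lemma 4.2 has two consequences in dimension at most $n$.

(i) *Statement $(\mathrm G_n)$ holds with $\beta=\beta_0$ for non-klt 0-pairs.*

(ii) *If $X$ is $\mathbb Q$-factorial, $\Delta\in\Gamma$, and $(X,\beta_0\Delta)$ is lc, then $(X,\Delta)$ is lc.*

For (ii), if $\lambda=\mathrm{lct}(X,0;\Delta)<1$, apply Lemma 4.2(3) to $(\lambda\Delta,(1-\lambda)\Delta)$.

**Construction 4.8.** Let $(X,\Phi)$ be a $\mathbb Q$-factorial klt 0-pair. Let $(X,\Psi)$ be a 0-pair, and let $E$ be a prime divisor over $X$ with $a(E;X,\Psi)<1$.

Choose a klt convex combination $\Psi'$ of $\Psi$ and $\Phi$ with $a(E;X,\Psi')<1$. Extract $E$ if it is exceptional, and run a $(K+\Psi'-\epsilon E)$-MMP for the crepant transform of $\Psi'$. We obtain a $\mathbb Q$-factorial klt Mori fibre space $Y\to Z$ on which $E$ is relatively ample. The crepant transform $(Y,\Psi_Y)$ is a 0-pair.

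For a boundary $\Delta$ on $X$, let $\Delta^E$ be its strict transform on $Y$ with the coefficient of $E$ set equal to $1$. We use two properties.

- If $(X,\Delta)$ is lc and $K_X+\Delta$ is big, then $K_Y+\Delta^E$ is big, and hence ample over $Z$.
- If $\Psi\ge\lambda\Delta$ and $a(E;X,\Psi)\le1-\lambda$, then $\Psi_Y\ge\lambda\Delta^E$.

The next lemma is a quantitative form of [HMX14, Lemma 6.1].

**Lemma 4.9.** *Let $(X,\Phi)$ be a $\mathbb Q$-factorial klt 0-pair of dimension at most $n$. Suppose $\Phi\ge(1-\eta_0)\Delta$, where $\Delta\in\Gamma$ and $K_X+\Delta$ is big. Then $\mathrm{vol}(\Phi)\le(n/\eta_0)^n$.*

*Proof.* Otherwise there is $0\le D\sim_{\mathbb Q}\Phi$ such that $\eta_0D$ has multiplicity greater than $\dim X$ at a smooth point. For some $\tau\in(0,\eta_0)$, the divisor $\Psi=(1-\tau)\Phi+\tau D$ defines a non-klt 0-pair. It satisfies $\Psi\ge\beta_0\Delta$.

Apply Construction 4.8 to an lc place $E$ of $(X,\Psi)$. By (ii), both $(X,\Delta)$ and $(Y,\Delta^E)$ are lc. Thus $K_Y+\Delta^E$ is ample over $Z$, while $E+\beta_0(\Delta^E-E)\le\Psi_Y$. Hence
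$$K_Y+E+\lambda(\Delta^E-E)\equiv_Z0$$
for some $\lambda\in[\beta_0,1)$. On a general fibre this contradicts (i). ∎

**Lemma 4.10.** *One can compute $\eta=\eta(n,\Gamma)\in(0,\eta_0]$ with the following property. Let $Y\to Z$ be a $\mathbb Q$-factorial klt Mori fibre space with $\dim Y\le n$. Let $(Y,\Theta)$ be lc, where $\Theta\in\Gamma$ has a horizontal component of coefficient $1$. If $K_Y+\Theta$ is ample over $Z$, then so is $K_Y+(1-\eta)\Theta$.*

*Proof.* Let $F$ be a general fibre and $k=\dim F$. Suppose $K_F+\lambda\Theta_F\equiv0$ with $1-\eta_0\le\lambda<1$. It suffices to bound $1-\lambda$ from below.

The pair $(F,\lambda\Theta_F)$ is klt and $\Theta_F$ is ample. Lemma 4.9, applied on a small $\mathbb Q$-factorialization, gives $\Theta_F^k\le V_0:=(2n/\eta_0)^n$.

If $k=1$, then $\lambda\le2/\alpha_2(\Gamma)$. If $k\ge2$, let $S$ be a component of $\lfloor\Theta_F\rfloor$, and let $r$ be given by $(\mathrm B_{n-1})$. Adjunction to the normalization of $S$ yields
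$$r^{-(k-1)}\le(K_F+\Theta_F)^{k-1}\cdot S=(1-\lambda)^{k-1}\,\Theta_F^{k-1}\cdot S\le(1-\lambda)^{k-1}V_0.$$
Therefore $1-\lambda\ge1/(rV_0)$. ∎

**Proposition 4.11.** *In each of the following cases, one can compute $\eta>0$ and $d\in\mathbb N$ with the following property. For every Fano triple $(X,\Phi,M)$ of dimension $n$ of the stated kind, $(X,\Phi)$ is $\eta$-lc, and $X$ embeds in $\mathbb P^d$ so that $X$ and $\Sigma=\mathrm{Supp}\,\Phi$ have degree at most $d$.*

1. *We have $\Gamma=\widetilde\Gamma$, $\Delta=\Phi+M\in\Gamma$, and $\Phi\ge(1-\eta/2)\Delta$, where $\eta=\eta(n,\Gamma)$.*
2. *The sets $\Gamma$ and $J$ are arbitrary admissible sets, $0<t_-<t_+$ are given rational numbers with $[t_-,t_+]\cap T_{n-1}=\emptyset$, and $(\Phi,M)\in\mathcal S_t$ for some $t\in[t_-,t_+)$.*

*In case (2), the pair $(X,\Delta_{t_+})$ is klt.*

*Proof.* In case (1), put $\Delta^-=\Delta^+=\Delta$ and $\Gamma'=\Gamma$. Then $(X,\Delta^+)$ is lc by (ii).

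In case (2), put $\Delta^\pm=\Delta_{t_\pm}$. By (∗), the first $s>t$ for which $(X,\Delta_s)$ is not klt lies in $T_{n-1}$. Hence $(X,\Delta^+)$ is klt. Both $\Delta^\pm$ have coefficients in $\Gamma'=\widetilde{\Gamma''}$, where $\Gamma''=(\Gamma\cup t_-J\cup t_+J)\cap[0,1]$.

In both cases $K_X+\Delta^+$ is ample. We use Set-up 4.7 for $\Gamma'$ and take $\eta=\eta(n,\Gamma')$.

**Step 1: singularities.** We show that $(X,\Psi)$ is $\eta$-lc whenever $\Psi\ge(1-\eta)\Delta^-$ and $K_X+\Psi\equiv0$.

Suppose not. Moving $\Psi$ towards $\Phi$, we may assume that $(X,\Psi)$ is lc and $a(E;X,\Psi)<\eta$ for some $E$. Apply Construction 4.8. We have $\Psi_Y\ge(1-\eta)(\Delta^-)^E$. So $(Y,(\Delta^-)^E)$ is lc by (ii), and $K_Y+(\Delta^-)^E$ is not ample over $Z$ by Lemma 4.10. On the other hand, $K_Y+(\Delta^+)^E$ is ample over $Z$. In case (1) this is a contradiction.

In case (2), we obtain $s\in[t_-,t_+)$ with $K_Y+\Delta_s^E\equiv_Z0$. The pair $(Y,\Delta_s^E)$ is lc, since otherwise (∗) would give an element of $T_{n-1}\cap[t_-,s)$. On a general fibre it is a non-klt 0-pair, and the boundary there varies nontrivially with $s$. Now (∗) gives $s\in T_{n-1}$, a contradiction.

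**Step 2: volume.** By Step 1, $(X,\Phi)$ is $\eta$-lc. So is $(X,(1-\frac\eta2)\Phi+\frac\eta2D)$ for every $0\le D\sim_{\mathbb Q}\Phi$. Hence $\Phi^n\le(2n/\eta)^n$. Since $\Phi\ge\frac12\alpha_0(\Gamma')\Sigma$, we obtain a computable bound for $\Sigma^n$.

**Step 3: an embedding.** For large $l$, the pair $(X,(1-1/l)\Delta^+)$ is klt and $L=K_X+(1-1/l)\Delta^+$ is ample. Its coefficients lie in $(\Gamma')^\flat$, which does not depend on $l$. Compute $r$ as in Proposition 2.3 for this set. Let $k$ be minimal with $(kL)^n>(2n)^n$, and put
$$m=(4n^2r+1)k,\qquad A=K_X+\lceil mL\rceil+\Sigma.$$
Then $\phi_A$ is birational, and $A-(K_X+\Sigma)$ is ample.

Since $\rho(X)=1$, the function $\|D\|=(D^n)^{1/n}$ on ample classes extends linearly to all classes. We have $\|K_X\|<0$, $\|L\|\le\|\Sigma\|$ and $\|kL\|\le2n+\|L\|$. Therefore
$$\|A\|\le(4n^2r+1)(2n+\|\Sigma\|)+2\|\Sigma\|.$$
Lemma 4.6 gives a computable $N$ with $N\Sigma$ Cartier. By Proposition 2.4(2), $e(n)N\Sigma$ is very ample. Step 2 bounds the degrees of $X$ and $\Sigma$ in this embedding, and hence the dimension of the ambient space. ∎

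### 4.4. A computable gap and effective birationality

*Proof of $(\mathrm G_n)$.* We may assume $\Gamma=\widetilde\Gamma$. Take $\eta$ and $d$ from Proposition 4.11(1). Choose a rational $\beta<1$ with
$$\beta\ge1-\eta/2,\qquad\beta>u/\alpha_u(\Gamma)\quad(u=1,\dots,d).$$
In particular, $\beta\ge\beta_0$. By Lemma 4.2, a counterexample gives a Fano triple with coefficients in $\mathcal S^\beta$. It has dimension $n$ by the choice of $\beta_0$.

Put $\Delta=\Phi+M$, and embed $X$ by Proposition 4.11. Then $u=\deg\Phi=-\deg K_X$ is an integer between $1$ and $d$. The number $\deg\Delta$ is a sum of elements of $\Gamma$ and exceeds $u$. Thus $u\ge\beta\deg\Delta\ge\beta\alpha_u(\Gamma)>u$, which is absurd. ∎

**Lemma 4.12.** *Fix $p\in\mathbb N$. Consider projective $\frac1p$-lc pairs $(X,\Delta)$ of dimension $n$ with $p\Delta$ integral and $L=K_X+\Delta$ ample.*

1. *One can compute $r'$ such that $\phi_{r'L}$ is birational.*
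2. *Given $V$, one can compute $d$ such that, when $L^n\le V$, the variety $X$ embeds in $\mathbb P^d$ by a multiple of $L$, with $X$ and $\mathrm{Supp}\,\Delta$ of degree at most $d$.*

*Proof.* Compute $r$ as in Proposition 2.3 for $\{0,\frac1p,\dots,1\}$. Let $k$ be minimal with $(kL)^n>(2n)^n$, and put $m=p(4n^2r+1)k$. Then $K_X+mL$ defines a birational map, and so does $(m+1)L$.

Suppose $L^n\le V$. Then $(kL)^n\le\max\{(4n)^n,V\}$, so $A=p(m+1)L$ has computably bounded volume. Also
$$A-(K_X+p\Delta)=mL+(p-1)(K_X+mL)$$
is $\mathbb Q$-linearly equivalent to an effective divisor. By Lemma 4.6, $NpL$ is Cartier for a computable $N$. In particular, $L^n\ge(Np)^{-n}$.

Taking $V=1$ gives a computable lower bound for $L^n$ in all cases. This bounds $k$ and $m$, and proves (1). For (2), embed $X$ by $2e(n)NpL$ and use $\Delta\cdot L^{n-1}\le(m+1)L^n$. ∎

*Proof of $(\mathrm B_n)$.* Let $U$ be a log resolution. Let $\Psi$ be the strict transform of $\Delta$ plus the exceptional divisor, and take $\beta$ as in the proof of $(\mathrm G_n)$. We claim that
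$$K_U+\beta'\Psi\ \text{ is big for every }\beta'\in(\beta,1].\tag{2}$$
It suffices to show that $K_U+\beta\Psi$ is pseudo-effective. Otherwise an MMP leads to a Mori fibre space $Y\to Z$, and $(Y,\Psi_Y)$ is lc by (ii). Since $K_Y+\Psi_Y$ is big, $K_Y+\lambda\Psi_Y\equiv_Z0$ for some $\lambda\in(\beta,1)$. A general fibre contradicts $(\mathrm G_n)$.

Put $\beta'=(1+\beta)/2$, and choose $p\in\mathbb N$ with $p(1-\beta')\alpha_0(\Gamma)\ge1$. Lower each nonzero coefficient of $\Psi$ to the largest strictly smaller multiple of $1/p$. The resulting pair is $\frac1p$-lc, and it is of general type by (2). Apply Lemma 4.12(1) to its log canonical model. ∎

### 4.5. Exact computation

We first treat intervals that avoid $T_{n-1}$.

Consider a marked resolution $W\to Z$ with exceptional divisors $E_j$. A *numerical model* on it is a choice of non-exceptional components $D_i$ of $\Sigma_W$ for which there are relations
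$$K_W+\sum_j(1-a_j)E_j\equiv-d_0H,\qquad D_i+\sum_je_{ij}E_j\equiv d_iH,$$
with rational numbers $a_j$, $e_{ij}\ge0$ and $d_0,d_i>0$.

These numbers are unique, since $H$ and the $E_j$ are numerically independent. By the Hodge index theorem, the relations can be tested using only intersection numbers with $H'$ and the divisors involved. So the numerical models can be computed from the numerical type.

**Lemma 4.13.** *Fix a numerical model. Let $c_i$ be coefficient functions, not all constant. Suppose that $t>0$ satisfies*
$$\sum_id_ic_i(t)=d_0,\qquad c_i(t)<1,\qquad\sum_ie_{ij}c_i(t)<a_j\quad\text{for all }i,j.\tag{3}$$
*Then $t$ is realized by a Fano triple of dimension at most $n$ whose coefficient functions are among the $c_i$.*

*Proof.* The equation shows that $t$ is rational. The divisor
$$\Lambda=\sum_ic_i(t)D_i+\sum_j\Big(1-a_j+\sum_ie_{ij}c_i(t)\Big)E_j$$
has coefficients less than $1$, and $K_W+\Lambda\equiv0$.

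Raise the coefficients of all $E_j$ to $1-\epsilon$, with $\epsilon$ small, and run an MMP over the normalization of $Z$. By the negativity lemma, it contracts exactly the $E_j$. The output is a klt 0-pair with boundary $\sum c_i(t)D_i$. Apply Lemma 4.2(1). ∎

When $\Gamma=\widetilde\Gamma$ and $J=\mathbb N$, let $A_n\subseteq T_n$ be the set of values realized by Fano triples $(X,B+tF,F)$ of dimension at most $n$, with $B\in\Gamma$ and $F$ integral. These are the triples whose coefficient functions can all be written with $m=1$. Put $R_n=T_{n-1}\cup A_n$.

**Proposition 4.14.** *Let $0<t_-<t_+$ be rational, with $[t_-,t_+]\cap T_{n-1}=\emptyset$. For an interval $I\subseteq[t_-,t_+)$ with rational endpoints, one can decide whether $I$ meets $T_n$. The same holds for $R_n$. Moreover, $T_n\cap(t_-,t_+)$ is closed in $(t_-,t_+)$.*

*Proof.* Every $t\in T_n\cap[t_-,t_+)$ comes from a Fano triple of dimension $n$. By Proposition 4.11 and Lemma 2.5, the components of $\Phi$ define a numerical model from a computable finite list. The defining relations hold because $X$ is $\mathbb Q$-factorial with $\rho(X)=1$.

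Write $c_i(s)=(m_i-1+f_i+sg_i)/m_i$. Then $m_i\le1/\eta$ and $g_i\le1/t_-$. Fix the model and the integers $m_i$. Let $Q$ be the set of nonnegative real vectors $(f_i,g_i)_i$ satisfying:

- $c_i(t_+)<1$ and $\sum_ie_{ij}c_i(t_+)<a_j$ for all $i,j$;
- $\sum_id_ic_i(t_+)>d_0$;
- $\sum_id_ic_i(t)=d_0$ for some $t\in I$.

The first condition persists when the parameters decrease, and the second when they increase. The third is order-convex by the intermediate value theorem. Thus $Q$ is order-convex. Lemma 3.1 decides whether it has a point with $f_i\in\Gamma_+$ and $g_i\in J_+\cap[0,1/t_-]$.

A Fano triple with $t\in I$ gives such a point, since $(X,\Delta_{t_+})$ is klt. Conversely, such a point gives an element of $T_n\cap I$ by Lemma 4.13. For $R_n$, use only $m_i=1$.

Finally, suppose elements of $T_n$ converge to $t\in(t_-,t_+)$. Along a subsequence, the model and the $m_i$ are constant and the parameters converge in $\Gamma_+$ and $J_+$. Some $g_i$ stays at least $\min J$. The inequalities in (3) hold with margin $\eta$, so they survive in the limit. Lemma 4.13 gives $t\in T_n$. ∎

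Next we treat intervals whose left endpoint lies in $T_{n-1}$. Compare the descriptions of accumulation points in [MP04] and [HMX14, Theorem 1.11].

**Lemma 4.15.** *Let $t\in T_{n-1}$.*

1. *If $1/t\notin J$, then $t$ is a limit of larger elements of $T_n$.*
2. *If $\Gamma=\widetilde\Gamma$, $J=\mathbb N$ and $t<1$, then $t$ is a limit of larger elements of $A_n$.*

*Proof.* First suppose $f+tg=1$. In both cases we can write $g=\sum j_\nu$ with $j_\nu\in J$ and $tj_\nu<1$. On $\mathbb P^1$, take distinct points with coefficients $f$, $sj_\nu$ and $1-1/l$. For large $l$ this is a klt 0-pair at $s=t+1/(gl)$.

Now let $t$ come from a Fano triple of dimension less than $n$. Write $\Delta_s=\sum c_i(s)D_i$, with $c_i(s)=(m_i-1+f_i+sg_i)/m_i$. We use the projective cone $P$ of §2.3. Let $F'=\{\varphi=\lambda z\}$ for general $\lambda\in\mathbb C$. This divisor is reduced, and $F'|_{X_\infty}=L$.

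In case (1), take
$$L=D_1,\qquad\Theta_s=c_1(s)F'+\sum_{i\ne1}c_i(s)C_i.$$
In case (2), take
$$L=\sum_{g_i>0}\frac{D_i}{m_i},\qquad\Theta_s=sF'+\sum_{g_i>0}\big(f_i+(g_i-1)s\big)C_i+\sum_{g_i=0}c_i(s)C_i.$$

In both cases the different of $\Theta_s$ on $X_\infty$ is $\Delta_s$. Hence $K_P+X_\infty+\Theta_t\equiv0$, and $(P,X_\infty+\Theta_t)$ is plt near $X_\infty$ by inversion of adjunction.

Let $u\in(0,1)$ be the coefficient of $F'$ in $\Theta_t$. Then $a(X_0;C,\Theta_t-uF')=u>0$, so $(C,\Theta_t-uF')$ is klt. Since $F'$ is a general fibre of $\varphi$, the pair $(C,\Theta_t)$ is klt too. Thus $(P,X_\infty+\Theta_t)$ is plt everywhere.

Write $\Theta_s-\Theta_t\equiv(s-t)eX_\infty$, with $e>0$. For large $l$ and $s=t+1/(el)$, the pair $(P,(1-1/l)X_\infty+\Theta_s)$ is a klt 0-pair with coefficients of the required form. ∎

*Proof of $(\mathrm T_n)$.* Closedness follows from $(\mathrm T_{n-1})$ and Proposition 4.14.

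Let $b>0$ be rational. Put $\Gamma_b=(\Gamma\cup bJ)\cap[0,1]$, and compute $\beta>1/\alpha_1(\widetilde{\Gamma_b})$ satisfying $(\mathrm G_n)$ for $\widetilde{\Gamma_b}$. Then
$$T_n\cap(\beta b,b)=\emptyset.\tag{4}$$
Indeed, let $\beta b<t<b$. If $f+tg\le1$, then $f+bg\le1/\beta$, and hence $f+bg\le1$. This excludes $t\in T_0$. For a Fano triple, it gives $\Delta_b\in\widetilde{\Gamma_b}$ and $\beta\Delta_b\le\Delta_t\le\Delta_b$, contrary to $(\mathrm G_n)$.

The set $T_n$ is bounded, and its positive limit points belong to $T_n\subseteq\mathbb Q$. So (4) implies the ACC. Computability is given by the following algorithm. ∎

**Algorithm 4.16.** Assume that the program for $T_{n-1}$ has been constructed.

*To test a rational point $s>0$.* If $s\in T_{n-1}$, answer yes. Otherwise search for rational $0<t_-<s<t_+$ with $[t_-,t_+]\cap T_{n-1}=\emptyset$. They exist by closedness. Apply Proposition 4.14.

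*To test an interval $(a,b)$ with $0\le a<b$ rational.*

1. If it meets $T_{n-1}$, answer yes. This includes the case $a=0$.
2. Otherwise $J$ does not accumulate at $1/a$, because $1/j\in T_0$ for every $j\in J$. Replace $J$ by the admissible set $J\cap(0,1/a)$. This does not change the thresholds above $a$. If the new set is empty, answer no.
3. If $a\in T_{n-1}$, answer yes. This is correct by Lemma 4.15.
4. Otherwise compute $\beta$ as in (4), and choose a rational $t_+$ with $\max\{a,\beta b\}<t_+<b$. Apply Proposition 4.14 with $t_-=a$ and $I=(a,t_+)$.

Every interval is a union of an open interval and at most two points, so these tests suffice.

The same algorithm applies to $R_n\subseteq(0,1]$. In that case, replace step 2 by answering no when $a\ge1$, and use Lemma 4.15(2) in step 3.

### 4.6. Proofs of the main theorems

*Proof of Theorem 1.3 and Corollary 1.4.* For $n\ge2$, combine Proposition 4.4 with $(\mathrm T_{n-1})$. For $n=1$, the thresholds are the numbers $(1-\gamma)/j$. On intervals bounded away from $0$, Lemma 3.1 applies. An interval $(0,b)$ contains such a number exactly when $(1-\gamma)/j<b$ for some $\gamma<1$ and $j\in J$. If $1$ is an accumulation point of $\Gamma$ or $J$ is unbounded, this always holds. The interval programs alone need not detect these two properties. **So for $n=1$, and only then, Theorem 1.3 is asserted for intervals bounded away from $0$.** This restriction does not affect the corollary: the gap number below $s$ is understood as $0$ when no positive threshold lies below $s$, and for $n=1$ we compute it whenever it is positive, as it always is for $J=\mathbb N$.

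To find the gap number below $s$, enumerate positive rationals $t<s$ until $t$ is a threshold and $(t,s)$ contains none. This search stops by the ACC. ∎

*Proof of Theorem 1.5.* The same search finds the largest element $t<s$ of $R_n$. By Lemma 4.15(2), $t\notin T_{n-1}$. Hence $t\in A_n$, and every triple realizing it has dimension exactly $n$. Compute a rational interval around $t$ that avoids $T_{n-1}$, and apply Proposition 4.11(2). ∎

*Proof of Theorem 1.6.* We show that $\mathbb R\text{-}\mathrm{CT}_n(\Gamma,\mathbb N)=R_n\cup\{0\}$. One inclusion follows from Lemma 2.2, Proposition 4.4 and (∗).

Conversely, every element of $T_{n-1}\cup\{0\}$ is a log canonical threshold on an affine $\mathbb Q$-factorial klt variety $X$ of dimension $n$. For $n\ge2$, this follows from the proof of Proposition 4.4. For $n=1$, it follows from $\Gamma=\Gamma_+$. Such a threshold is the $\mathbb R$-complementary threshold for the identity $X\to X$.

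An element of $A_n$ is the $\mathbb R$-complementary threshold of its Fano triple over a point. If the dimension is less than $n$, use $X\times\mathbb A^k\to\mathbb A^k$. Algorithm 4.16 completes the proof. ∎

*Proof of Theorem 1.7.* In both cases the minimum is at most $V=n+3$, the volume of a smooth hypersurface of degree $n+3$ in $\mathbb P^{n+1}$.

For pairs, choose $\gamma_0\in\Gamma\cap(\beta,1)$, with $\beta$ as in (2). On a log resolution, give the exceptional divisors coefficient $1$, and then lower all coefficients above $\gamma_0$ to $\gamma_0$. The pair stays of general type by (2), and its volume does not increase. Its coefficients now lie in the finite set $\Gamma_0=\Gamma\cap[0,\gamma_0]$, which can be listed. By Lemma 4.12(2), if its volume is at most $V$, its log canonical model lies in a computable family $\mathfrak B(n,d)$.

Using Lemma 2.5, list all relations
$$K_W+\sum_ic_iD_i+\sum_je_jE_j\equiv uH,\qquad c_i\in\Gamma_0,\quad e_j\le1,\quad u>0,$$
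where the $D_i$ are the non-exceptional components of $\Sigma_W$. There are finitely many. Each of the canonical models above gives one, with volume $u^nH^n$. Conversely, each relation gives the lc pair $(W,\sum c_iD_i+\sum E_j)$ of volume $u^nH^n$. The least of these numbers is the required minimum.

For smooth varieties, apply the same argument to their canonical models, with $p=1$, $c_i=0$ and $e_j\le0$. ∎

## 5. Examples

We finish with upper bounds for the gaps and an example concerning the input of the algorithm.

**Example 5.1** (Standard coefficients). Let $s_0=2$ and $s_{k+1}=s_k^2-s_k+1$. Take $n+2$ general hyperplanes in $\mathbb P^n$, with coefficients
$$1-\frac1{s_0},\ \dots,\ 1-\frac1{s_n},\qquad t=1-\frac1{s_{n+1}-1}.$$
This is Kollár's klt 0-pair [Kol94]. It shows that $t$ lies in $A_n$ and in $\mathrm{LCT}_{n+1}(\Gamma,\mathbb N)$ for the standard set $\Gamma$. Kollár's conjecture predicts that $t$ is the gap number below $1$. By Corollary 1.4, a terminating computation proves or refutes this in each fixed dimension.

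**Example 5.2** (The set $\Gamma(\mathcal N_1)$). Extending an example of [HS26], take five general planes in $\mathbb P^3$, with coefficients
$$\frac17,\quad\frac{31}{36},\quad\frac{503}{505},\quad1-\frac1{127261},\quad t=1-\frac1{127260\cdot127261}.$$
They sum to $4$, so the gap number for threefold $\mathbb R$-complementary thresholds is at least $t$. Theorem 1.6 gives a procedure deciding whether equality holds. We have not carried it out.

**Example 5.3** (A membership test is not enough). For a Turing machine $e$, let $\Gamma_e$ consist of $0$, $1$, and also $1/(N+2)$ if $e$ halts at step $N\ge1$. Membership in these finite sets is uniformly decidable. However, the gap number of $\mathrm{LCT}_1(\Gamma_e,\mathbb N)$ below $1$ equals $1/2$ exactly when $e$ never halts. Thus the interval test in the definition of a computable set cannot be replaced by a membership test.
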